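\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*}
\usepackage{hyperref}

\title[The vector-valued Hausdorff--Young inequality]{The vector-valued Hausdorff--Young inequality depends on the group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We show that the Fourier type of a Banach space depends on the underlying group: for every $p \in (1,2)$, neither of Fourier type $p$ and Walsh type $p$ implies the other.
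More generally, we determine all pairs of locally compact abelian groups such that the vector-valued Hausdorff--Young inequality passes from the first to the second.
We also answer a question of Pisier on the completely bounded norm of the Fourier transform.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact abelian group with dual group $\widehat G$, and normalise the two Haar measures so that the Plancherel formula holds. Given a complex Banach space $X$ and $f \in C_c(G) \otimes X$, set
\[
\hat f(\xi) = \int_G f(x) \, \xi(x) \,dx \qquad \forall \xi \in \widehat G.
\]
For $p \in [1,2]$, with conjugate exponent $p'$, we write $H_p(G,X)$ for the least $C \in [0,\infty]$ such that
\begin{equation}\label{eq:HY}
\|\hat f\|_{L^{p'}(\widehat G;X)} \leq C \|f\|_{L^p(G;X)}
\end{equation}
for all such $f$.

When $X = \C$, this is the Hausdorff--Young inequality, and Babenko \cite{Bab} and Beckner \cite{Bec} showed that $H_p(\R^n,\C) = (B_p)^n$, where $B_p = p^{1/2p}/(p')^{1/2p'}$. Cowling, Martini, M\"uller and Parcet \cite{CMMP} studied the corresponding constants on Lie groups, many of which have since been computed by Qiu and Xiong \cite{QX} and by Wu and Yang \cite{WY}. One source of the problems in \cite{CMMP} was the study of the inequality with vector coefficients \cite{GMP}, and that paper closes with a question about such coefficients. They are our subject here.

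For a general space $X$, the first issue is whether \eqref{eq:HY} holds at all. One says that $X$ has \emph{Fourier type $p$ with respect to $G$} if $H_p(G,X) < \infty$. This notion is due to Peetre \cite{Pee} for $G = \R$ and to Milman \cite{Mil} in general. The basic results suggest that the group, provided that it is infinite, plays no role. Fourier type $2$ characterises the spaces isomorphic to a Hilbert space \cite{Kwa}. The space $L^r$ has Fourier type $\min\{r,r'\}$ with respect to every group. Bourgain \cite{Bou82,Bou88} proved, both for the circle $\T$ and for the Cantor group, that $X$ has Fourier type $p$ for some $p>1$ exactly when it is $B$-convex. For the three classical groups there is a complete answer.

\begin{theorem}[see K\"onig \cite{Kon} and {\cite[Section 2.4]{HNVW}}]\label{thm:classical}
For all $p \in [1,2]$, the properties of having Fourier type $p$ with respect to $\R$, $\T$ and $\Z$ are equivalent.
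\end{theorem}

It is a long-standing problem whether this equivalence extends to all infinite groups; we refer to \cite{And,GKKT,PW} for background. The main test case is the Cantor group $\D = \Z_2^{\N}$, where $\Z_m$ denotes the cyclic group of order $m$. Its characters are the Walsh functions, and Fourier type with respect to $\D$ is called \emph{Walsh type}. To our knowledge, no space was known to distinguish between two infinite groups. We prove that the problem has a negative answer, in both directions.

\begin{theorem}\label{thm:walsh}
For all $p \in (1,2)$, there are separable, uniformly convex Banach spaces $X$ and $Y$ such that
\[
H_p(\T,X) < \infty = H_p(\D,X) \qquad\text{and}\qquad H_p(\D,Y) < \infty = H_p(\T,Y).
\]
\end{theorem}

In fact we can say exactly which features of a group are seen by Fourier type. Let $G_c$ be the union of the compact subgroups of $G$; this is a closed subgroup. A \emph{finite section} of $G$ is a group isomorphic to $C/C'$, where $C' \subseteq C$ are compact open subgroups of $G_c$. We say that $G$ has \emph{bounded exponent} if it is annihilated by a positive integer. Let $\Sec(G)$ be the family consisting of the finite sections of $G$ and, when $G$ does not have bounded exponent, of all finite cyclic groups as well.

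\begin{theorem}\label{thm:main}
Let $G$ and $G'$ be locally compact abelian groups, and $p \in (1,2)$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item\label{en:implies} Every Banach space with Fourier type $p$ with respect to $G$ has Fourier type $p$ with respect to $G'$.
\item\label{en:chain} There is $M \in \N$ such that every $A \in \Sec(G')$ has a chain of subgroups
\[
\{0\} = A_0 \subseteq A_1 \subseteq \dots \subseteq A_M = A
\]
in which each factor $A_j/A_{j-1}$ belongs to $\Sec(G)$ or has order at most $M$.
\end{enumerate}
\end{theorem}

Condition \ref{en:chain} is purely algebraic and does not involve $p$. For example, $\Z_4^\N$ defines the same class of spaces as $\D$, while $\T^\N$ and the $2$-adic numbers define the same class as $\R$. Three further consequences follow at once by checking \ref{en:chain}.

\begin{corollary}
Let $p \in (1,2)$.
\begin{enumerate}[label=(\roman*)]
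\item Fourier type $p$ with respect to $G$ implies Fourier type $p$ with respect to $\R$ if and only if $G$ does not have bounded exponent.
\item The opposite implication holds if and only if the finite sections of $G$ can be generated by a bounded number of elements.
\item For a set $P$ of primes, let $G_P = \prod_{r \in P} \Z_r^\N$. Fourier type $p$ with respect to $G_P$ implies Fourier type $p$ with respect to $G_{P'}$ if and only if $P' \subseteq P$. In particular, there is a continuum of inequivalent notions of Fourier type $p$.
\end{enumerate}
\end{corollary}

Behind these results is a new scalar Hausdorff--Young inequality. Finite abelian groups will carry the counting measure, and their duals the uniform probability measure. For a function $f$ on a product $B \times A$, or on $\widehat B \times \widehat A$, let $\|f\|_{u,p}$ be the norm obtained by taking first the $L^p$ norm in the second variable, and then the $L^u$ norm in the first. When $u \leq p \leq 2$, Minkowski's inequality gives $\|\hat f\|_{u',p'} \leq \|f\|_{u,p}$. When $u>p$ this is false in general, but it survives if the two groups are arithmetically unrelated.

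\begin{theorem}\label{thm:mixed}
For all $p \in (1,2)$ there is $c_p \in (0,(2p')^{-2}]$ with the following property. Let $A$ and $B$ be finite abelian groups. Suppose that multiplication by the integer $\lambda \geq 1$ annihilates one of them and has a kernel of order $\kappa$ on the other. If $0 < \delta \leq c_p/\log_2(2\lambda)$ and $1/u = 1/p - \delta$, then
\begin{equation}\label{eq:mixed}
\|\hat f\|_{u',p'} \leq \kappa^{\delta} \, \|f\|_{u,p} \qquad \forall f : B \times A \to \C.
\end{equation}
\end{theorem}

When $B=A$ we have $\kappa = |A|$, and the characteristic function of the diagonal gives equality. The idea of the proof is that a product of groups of coprime orders has no such diagonal: each of its subgroups is a product of subgroups. An approximate version of this fact holds for sets with small sumset, and the Balog--Szemer\'edi--Gowers theorem links these to near-extremisers of the Hausdorff--Young inequality. The use of additive combinatorics to study near-extremisers is familiar from the work of Christ \cite{Chr}.

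The spaces in Theorem \ref{thm:walsh} are then explicit. For instance, $X$ is the $\ell^p$ sum over $n$ of the spaces of functions on $\Z_2^n$ with the norms
\[
\bigl( \|x\|_p^p + \|\hat x\|_{s_n}^p \bigr)^{1/p}, \qquad \frac{1}{s_n} = \frac{1}{p'} - \sqrt{\frac{c_p}{3n}}.
\]
The second term is slightly too large for Walsh type $p$. For the circle, the room provided by \eqref{eq:mixed} allows the first term to absorb the excess.

Finally, we return to the question at the end of \cite{CMMP}, which is attributed there to Pisier (2002). It asks whether the Babenko--Beckner constant persists with matrix coefficients, when the Lebesgue spaces carry their natural operator space structures. A short argument, independent of the above, shows that it does not.

\begin{theorem}\label{thm:cb}
For all $p \in (1,2)$, the completely bounded norm of the Fourier transform from $L^p(\R^n)$ to $L^{p'}(\R^n)$ is equal to $1$.
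\end{theorem}

\subsection*{Plan of the paper}
Section \ref{s:finite} reduces Fourier type with respect to $G$ to a uniform estimate over the family $\Sec(G)$. Theorem \ref{thm:mixed} is proved in Section \ref{s:mixed}. In Section \ref{s:cantor} we construct the finite-dimensional spaces from which all our examples are built, and deduce Theorem \ref{thm:walsh}. The general case, Theorem \ref{thm:main}, follows in Section \ref{s:lca}. Section \ref{s:cb} contains the proof of Theorem \ref{thm:cb}.

\section{Fourier type and finite groups}\label{s:finite}

From now on $p \in (1,2)$ is fixed and $q=p'$. The transference arguments of this section are of a standard kind (compare \cite{And,GKKT,Kon}); we include them in order to have the precise statement that we need.

\begin{lemma}\label{lem:basic}
Let $X$ be a Banach space.
\begin{enumerate}[label=(\roman*)]
\item\label{en:sub} If $U$ is an open subgroup of $G$ and $C$ is a compact subgroup of $U$, then $H_p(U/C,X) \leq H_p(G,X)$.
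\item\label{en:ext} If $B_1$ is a subgroup of a finite abelian group $B$, then
\[
H_p(B,X) \leq H_p(B_1,X) \, H_p(B/B_1,X).
\]
Moreover $H_p(B,X) \leq |B|^{1/q}$.
\item\label{en:prod} For all locally compact abelian groups $G_1$ and $G_2$,
\[
H_p(G_1,\C) \, H_p(G_2,X) \leq H_p(G_1 \times G_2,X) \leq H_p(G_1,X) \, H_p(G_2,X).
\]
\item\label{en:kron} $H_p(\T^d,X) \leq H_p(\T,X)$ and $H_p(\Z^d,X) \leq H_p(\Z,X)$ for all $d \geq 1$.
\item\label{en:cyc} $H_p(\Z,X) \leq \liminf_{m \to \infty} H_p(\Z_m,X)$, and $H_p(\Z_m,X) \leq \frac{\pi}{2} H_p(\T,X)$ for all $m$.
\item\label{en:sum} If $X$ is the $\ell^p$ sum of spaces $X_j$, then $H_p(G,X) = \sup_j H_p(G,X_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{en:sub}. Lift a function from $U/C$ to $U$ and extend it by zero. The ratio of the two norms in \eqref{eq:HY} does not change.

\ref{en:ext}. Let $y$ range over a set of representatives of $B/B_1$, and let $f_y$ be the restriction of $f(y+\cdot)$ to $B_1$. For characters $\xi$ of $B$ and $\zeta$ of $B/B_1$,
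\[
\hat f(\xi\zeta) = \sum_y \zeta(y) \, \xi(y) \, \widehat{f_y}(\xi|_{B_1}).
\]
For fixed $\xi$, the $L^q$ norm in $\zeta$ is at most $H_p(B/B_1,X) (\sum_y \|\widehat{f_y}(\xi|_{B_1})\|^p)^{1/p}$. Take the $L^q$ norm in $\xi$, apply Minkowski's inequality, and use \eqref{eq:HY} on $B_1$. The last assertion holds because $\|\hat f\|_{\infty} \leq \|f\|_1 \leq |B|^{1/q} \|f\|_p$.

\ref{en:prod}. The upper bound is proved as in \ref{en:ext}. The lower bound follows by testing on the product of a scalar function on $G_1$ and a vector-valued function on $G_2$.

\ref{en:kron}. Let $F$ be an $X$-valued trigonometric polynomial on $\T^d$. For large $m$, the polynomial $F_m(t) = F(t,mt,\dots,m^{d-1}t)$ on $\T$ has the same nonzero coefficients as $F$. By equidistribution, its $L^p$ and $L^q$ norms tend to those of $F$. Both inequalities follow.

\ref{en:cyc}. The first inequality follows by approximating the $L^q$ norm of a trigonometric polynomial by Riemann sums. For the second, given $f$ on $\Z_m$, let $F$ be the function on $\T = \R/\Z$ equal to $f(j)$ on $[j/m,(j+1)/m)$. Then $\|F\|_p = m^{-1/p} \|f\|_p$, and $\|\hat F(k)\| \geq \frac{2}{\pi m} \|\hat f(k)\|$ when $|k| \leq m/2$. Apply \eqref{eq:HY} to $F$.

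\ref{en:sum}. This follows from Minkowski's inequality, since $p \leq q$.
\end{proof}

\begin{proposition}\label{prp:reduction}
A Banach space $X$ has Fourier type $p$ with respect to $G$ if and only if
\begin{equation}\label{eq:uniform}
\sup_{B \in \Sec(G)} H_p(B,X) < \infty.
\end{equation}
\end{proposition}
\begin{proof}
We use the structure theory in \cite[Sections 9 and 24]{HR}. We may write $G = \R^d \times G_1$, where $G_1$ has a compact open subgroup. Every compact subset of $G$ lies in a compactly generated open subgroup $U$, and $U$ has arbitrarily small compact subgroups $C$ such that
\begin{equation}\label{eq:elementary}
U/C \cong \R^d \times \T^a \times \Z^b \times B,
\end{equation}
with $B$ finite. The preimages of $\T^a$ and $\T^a \times B$ are compact open subgroups of $G_c$, so $B$ is a finite section of $G$. Averaging over small subgroups $C$ approximates any $f \in C_c(U) \otimes X$ in $L^1$ and in $L^p$. By Fatou's lemma and Lemma \ref{lem:basic}\ref{en:sub}, $H_p(G,X)$ is therefore the supremum of the constants of the groups \eqref{eq:elementary}.

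Assume \eqref{eq:uniform}. If $G$ has bounded exponent, then $a=b=d=0$ in \eqref{eq:elementary}, and there is nothing more to prove. Otherwise $\Sec(G)$ contains the cyclic groups, so $X$ has Fourier type $p$ with respect to $\Z$, $\T$ and $\R$, by Lemma \ref{lem:basic}\ref{en:cyc} and Theorem \ref{thm:classical}. As $d$ is fixed, parts \ref{en:prod} and \ref{en:kron} of the lemma bound the constants of the groups \eqref{eq:elementary} uniformly.

Conversely, assume that $H_p(G,X) < \infty$. If $B$ is a finite section, then $\R^d \times B$ is the quotient of an open subgroup of $G$ by a compact subgroup, whence $H_p(B,X) \leq H_p(G,X)/H_p(\R^d,\C)$. It remains to treat the cyclic groups when $G$ does not have bounded exponent. If $a+b+d>0$ for one of the groups \eqref{eq:elementary}, then $X$ has Fourier type $p$ with respect to one of $\R$, $\T$ and $\Z$, by part \ref{en:prod}. If not, all these groups are finite sections. Their exponents are unbounded, since an integer that annihilated all of them would annihilate $G$. So $G$ has arbitrarily large cyclic sections, and $H_p(\Z,X) < \infty$ by part \ref{en:cyc}. In both cases, Theorem \ref{thm:classical} and part \ref{en:cyc} give $\sup_m H_p(\Z_m,X) < \infty$.
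\end{proof}

\section{Mixed norms of the Fourier transform}\label{s:mixed}

In this section $A$, $B$, $\lambda$ and $\kappa$ are as in Theorem \ref{thm:mixed}, and $L = \log_2(2\lambda) \geq 1$. We denote by $\pi_A$ and $\pi_B$ the projections of $B \times A$ onto its factors.

For a finite subset $S$ of an abelian group, $kS$ denotes the $k$-fold sumset, and $k \cdot S$ the dilate $\{kx : x \in S\}$. The \emph{energy} $E(S)$ is the number of solutions of $x_1+x_2=x_3+x_4$ in $S$. We need three results from additive combinatorics, valid for nonempty finite sets in any abelian group \cite[Chapters 2 and 6]{TV}.
\begin{enumerate}[label=(\alph*)]
\item (Pl\"unnecke--Ruzsa.) If $|S+S| \leq K|S|$, then $|kS-lS| \leq K^{k+l}|S|$ for all $k,l \geq 1$.
\item (Ruzsa's covering lemma.) If $|R+S| \leq K|S|$, then $R \subseteq S-S+Y$ for some set $Y$ with $|Y| \leq K$.
\item (Balog--Szemer\'edi--Gowers.) There is an absolute constant $C_0 \geq 1$ such that, if $K \geq 2$ and $E(S) \geq |S|^3/K$, then some $S' \subseteq S$ satisfies $|S'| \geq K^{-C_0}|S|$ and $|S'+S'| \leq K^{C_0}|S'|$.
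\end{enumerate}

Our first lemma says that a set with small sumset occupies a large part of a product set. The estimate \eqref{eq:dilates} in its proof is a case of Bukh's theorem on sums of dilates \cite{Buk}; we give the argument to make clear that torsion causes no difficulty.

\begin{lemma}\label{lem:product}
If $S \subseteq B \times A$ is nonempty and $|S+S| \leq K|S|$, then
\[
|\pi_B S| \, |\pi_A S| \leq \kappa K^{10L} |S|.
\]
\end{lemma}
\begin{proof}
Let $D = S-S$. By (a) and (b), $D+D \subseteq D+Y$ with $|Y| \leq K^5$. If $k \cdot D \subseteq D + Y_k$, then
\[
(2k) \cdot D \subseteq D + Y + 2 \cdot Y_k \qquad\text{and}\qquad (2k+1) \cdot D \subseteq D+Y+Y+2 \cdot Y_k.
\]
Starting from $Y_1 = \{0\}$ and following the binary digits of $\lambda$, we obtain $\lambda \cdot D \subseteq D+Y_\lambda$ with $|Y_\lambda| \leq K^{10 \log_2 \lambda}$. Since $S$ lies in a translate of $D$, and $|D+D| \leq K^4|S|$,
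\begin{equation}\label{eq:dilates}
|S + \lambda \cdot S| \leq |D+D| \, |Y_\lambda| \leq K^{10L} |S|.
\end{equation}

The statement is symmetric in $A$ and $B$, so we may suppose that $\lambda$ annihilates $A$. Then $\lambda \cdot S = (\lambda \cdot \pi_B S) \times \{0\}$, and this set has at least $|\pi_B S|/\kappa$ elements. For each $a \in \pi_A S$, the set $S+\lambda \cdot S$ contains a translate of it inside $B \times \{a\}$. Hence $|S+\lambda \cdot S| \geq |\pi_A S| \, |\pi_B S|/\kappa$.
\end{proof}

For $S \subseteq B \times A$, let $m(S)$ be the largest measure of a fibre $S_b = \{ a : (b,a) \in S\}$. We use the same notation for subsets $\Sigma$ of $\widehat B \times \widehat A$; there both $|\Sigma|$ and $m(\Sigma)$ refer to the probability measures. Put $C_1 = 12 C_0$.

\begin{lemma}\label{lem:split}
Let $S \subseteq B \times A$ be nonempty, and $K \geq 2$. There is $Z \subseteq A$ such that
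\[
|Z| \leq \kappa K^{C_1 L} m(S) \qquad\text{and}\qquad E(S \setminus (B \times Z)) \leq |S|^3/K.
\]
\end{lemma}
\begin{proof}
Begin with $Z = \emptyset$, and let $R = S \setminus (B \times Z)$. Suppose that $E(R) > |S|^3/K$. Then $E(R) \geq |R|^3/K$, and also $|R| \geq |S|/K$, because $E(R) \leq |R|^3$. By (c), there is $S' \subseteq R$ with $|S'| \geq K^{-C_0-1}|S|$ and $|S'+S'| \leq K^{C_0}|S'|$. As $|\pi_B S'| \geq |S'|/m(S)$, Lemma \ref{lem:product} gives
\[
|\pi_A S'| \leq \kappa K^{10 C_0 L} m(S).
\]
Add $\pi_A S'$ to $Z$ and repeat. Each step removes $S'$ from $R$, so the process stops after at most $K^{C_0+1}$ steps. Finally, $C_0+1+10C_0L \leq C_1 L$.
\end{proof}

We now fix
\[
\gamma = \min\Bigl\{ \frac1p - \frac12, \frac1q \Bigr\}, \qquad c_p = \frac{\gamma^2}{12 C_1},
\]
so that $c_p \leq (2q)^{-2}$, and take $\delta$ and $u$ as in Theorem \ref{thm:mixed}. For a nonempty subset $S$ of $B \times A$ or of $\widehat B \times \widehat A$, write
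\[
[S] = |S|^{1/u} \, m(S)^\delta.
\]
This equals $\|\one_S\|_{u,p}$ when all nonempty fibres of $S$ have the same measure.

\begin{lemma}\label{lem:restricted}
Let $S \subseteq B \times A$ and $\Sigma \subseteq \widehat B \times \widehat A$ be nonempty. If $|f| \leq \one_S$ and $|h| \leq \one_\Sigma$, then
\[
\Bigl| \int \hat f \, h \Bigr| \leq \bigl(1+2^{C_1L/2}\bigr) \, \kappa^\delta \, [S] \, [\Sigma].
\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $I$, and set
\[
V = |S| \, |\Sigma|, \qquad w = \frac{V}{\kappa \, m(S) \, m(\Sigma)}, \qquad R = \max\{V,1/V\}.
\]
Then $\kappa^\delta [S] [\Sigma] = V^{1/p} w^{-\delta}$. The estimate $\|\hat f\|_\infty \leq \|f\|_1$ and the Plancherel formula give
\[
I \leq \min\{V,V^{1/2}\} \leq V^{1/p} R^{-\gamma}.
\]
This suffices if $R^\gamma \geq w^\delta$. We may therefore assume that $R < w^\beta$, where $\beta = \delta/\gamma$; in particular $w>1$.

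Apply Lemma \ref{lem:split} with $K = 2w^{8\beta}$, and write $f = f_0+f_1$, where $f_0$ is the part of $f$ supported in $B \times Z$. Since $\|\hat f_1\|_4^4 = \|f_1 * f_1\|_2^2 \leq |S|^3/K$, H\"older's inequality yields
\begin{equation}\label{eq:f1}
\Bigl| \int \hat f_1 \, h \Bigr| \leq K^{-1/4} V^{3/4}.
\end{equation}
For each $\theta \in \widehat B$, the function $\hat f_0(\theta,\cdot)$ is the Fourier transform of a function supported in $Z$. Hence $\|\hat f_0(\theta,\cdot)\|_\infty^2 \leq |Z| \, \|\hat f_0(\theta,\cdot)\|_2^2$, by the Cauchy--Schwarz inequality. Integrating over the fibres of $\Sigma$, and then in $\theta$, we get
\[
\int_\Sigma |\hat f_0|^2 \leq m(\Sigma) \, |Z| \, \|\hat f_0\|_2^2 \leq m(\Sigma) \, |Z| \, |S|.
\]
Consequently
\begin{equation}\label{eq:f0}
\Bigl| \int \hat f_0 \, h \Bigr| \leq \bigl( m(\Sigma) \, |Z| \, V \bigr)^{1/2} \leq K^{C_1L/2} \, V w^{-1/2}.
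\end{equation}
Both $V^{3/4}$ and $V$ are at most $V^{1/p} R \leq V^{1/p} w^\beta$. So \eqref{eq:f1} and \eqref{eq:f0} imply that
\[
I \leq V^{1/p} \bigl( w^{-\beta} + 2^{C_1L/2} \, w^{\beta + 4C_1L\beta - 1/2} \bigr).
\]
Our choice of $c_p$ ensures that $\beta \leq 1/(12C_1L)$, and hence $(2+4C_1L)\beta \leq 1/2$. Thus the last exponent is at most $-\beta$. As $w^{-\beta} \leq w^{-\delta}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Let $N = |A| \, |B|$. We claim that every nonzero function $f$ on $B \times A$ is a finite sum $\sum_i t_i f_i$, where $t_i>0$, $|f_i| \leq \one_{S_i}$ and
\begin{equation}\label{eq:atoms}
\sum_i t_i \, [S_i] \leq C \log^2(2N) \, \|f\|_{u,p},
\end{equation}
with an absolute constant $C$. Indeed, suppose that $\max |f| = 1$, so that $\|f\|_{u,p} \geq 1$. The set where $|f| \leq 1/N$, if nonempty, forms one piece, with $t_i = 1/N$ and $[S_i] \leq N$. Divide the rest of $B \times A$ into $O(\log 2N)$ sets, on each of which $t/2 < |f| \leq t$ for some $t$. Divide each of these, by sorting its fibres according to their size, into $O(\log 2N)$ sets $S$ whose nonempty fibres have measure at least $m(S)/2$. Since $u/p = 1+u\delta$, each such set satisfies
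\[
\|\one_S\|_{u,p}^u = \sum_b |S_b|^{1+u\delta} \geq |S| \, (m(S)/2)^{u\delta},
\]
so $t[S] \leq 4 \|f\|_{u,p}$. This proves \eqref{eq:atoms}. The same decomposition is available on $\widehat B \times \widehat A$, because the two sides of \eqref{eq:atoms} scale in the same way when the measures are multiplied by constants.

Lemma \ref{lem:restricted} and duality now give
\[
\|\hat f\|_{u',p'} \leq C_\lambda \log^4(2N) \, \kappa^\delta \, \|f\|_{u,p},
\]
where $C_\lambda$ depends only on $\lambda$. We remove the extra factors by the tensor power trick. The groups $A^n$ and $B^n$ satisfy the hypothesis of the theorem with the same $\lambda$, and with $\kappa^n$ in place of $\kappa$. Applying the last inequality to $f^{\otimes n}$ on $B^n \times A^n$, we obtain
\[
\|\hat f\|_{u',p'}^n \leq C_\lambda \log^4(2N^n) \, \kappa^{n\delta} \, \|f\|_{u,p}^n.
\]
Taking $n$th roots and letting $n \to \infty$ gives \eqref{eq:mixed}.
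\end{proof}

\section{The circle and the Cantor group}\label{s:cantor}

Given $\sigma \geq 1$, let us call two finite abelian groups \emph{$\sigma$-coprime} if they satisfy the hypothesis of Theorem \ref{thm:mixed} with $2\lambda\kappa \leq 2^\sigma$. All our examples come from the next result.

\begin{proposition}\label{prp:block}
Let $A$ be a nontrivial finite abelian group and $\sigma \geq 1$. There is a Banach space $X_{A,\sigma}$ of dimension $|A|$ such that
\begin{equation}\label{eq:bad}
H_p(A,X_{A,\sigma}) \geq \tfrac12 \, 2^{\sqrt{c_p \log_2 |A| / \sigma}},
\end{equation}
while
\begin{equation}\label{eq:good}
H_p(B,X_{A,\sigma}) \leq 5
\end{equation}
for every finite abelian group $B$ that is $\sigma$-coprime to $A$.
\end{proposition}
\begin{proof}
Set
\[
\ell = \log_2 |A|, \qquad \delta = \frac{c_p}{\sigma}, \qquad \epsilon = \sqrt{\frac{\delta}{\ell}}, \qquad \frac1s = \frac1q - \epsilon, \qquad \frac1u = \frac1p - \delta.
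\]
Since $\epsilon \leq \sqrt{c_p} \leq 1/(2q)$, we have $q < s \leq 2q$. Let $X = X_{A,\sigma}$ be the space of functions $x : A \to \C$ with the norm
\[
\|x\|_X = \bigl( \|x\|_{\ell^p(A)}^p + \|\hat x\|_{L^s(\widehat A)}^p \bigr)^{1/p}.
\]

To prove \eqref{eq:bad}, define $f : A \to X$ by $f(a) = \one_{\{a\}}$. Then $\|f\|_{\ell^p(A;X)} = (2|A|)^{1/p}$. For each $\xi \in \widehat A$, the vector $\hat f(\xi) \in X$ is the character $\xi$ itself. Its Fourier transform equals $|A|$ at one point of $\widehat A$ and vanishes elsewhere, so
\[
\|\hat f(\xi)\|_X \geq |A|^{1-1/s} = |A|^{1/p+\epsilon}.
\]
Therefore $H_p(A,X) \geq \frac12 |A|^\epsilon = \frac12 \, 2^{\sqrt{\delta \ell}}$.

We turn to \eqref{eq:good}. A function $f : B \to X$ may be viewed as a scalar function on $B \times A$. Let $Tf$ be its Fourier transform in both variables, viewed as a function from $\widehat B$ to $W = L^s(\widehat A)$. We estimate $T$ in two ways.

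First, apply the scalar Hausdorff--Young inequality on $B$ with exponent $s'$, for each fixed point of $\widehat A$, and then Minkowski's inequality. This gives
\begin{equation}\label{eq:first}
\|Tf\|_{L^s(\widehat B;W)} \leq \Bigl( \sum_{b \in B} \|\widehat{f(b)}\|_W^{s'} \Bigr)^{1/s'} \leq \|f\|_{\ell^{s'}(B;X)}.
\end{equation}
Second, $\|y\|_W \leq |A|^\epsilon \|y\|_{L^q(\widehat A)}$ for all $y$, since each point of $\widehat A$ has measure $1/|A|$. Moreover $\delta \leq c_p/\log_2(2\lambda)$ and $\kappa^\delta \leq 2^{c_p} \leq 2$. So Theorem \ref{thm:mixed} gives
\begin{equation}\label{eq:second}
\|Tf\|_{L^{u'}(\widehat B;W)} \leq 2|A|^\epsilon \, \|f\|_{\ell^u(B;\ell^p(A))} \leq 2|A|^\epsilon \, \|f\|_{\ell^u(B;X)}.
\end{equation}

The spaces $X$ and $W$ are the same in \eqref{eq:first} and \eqref{eq:second}, so we may use the Riesz--Thorin theorem for Bochner spaces \cite[Section 2.2]{HNVW}. As $1/s' = 1/p+\epsilon$, we have $1/p = (1-\tau)/s' + \tau/u$ for $\tau = \epsilon/(\epsilon+\delta)$. Since $\tau \leq \min\{1,\epsilon/\delta\}$,
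\[
\|T\|_{\ell^p(B;X) \to L^q(\widehat B;W)} \leq (2|A|^\epsilon)^\tau \leq 2 \cdot 2^{\ell\epsilon^2/\delta} = 4.
\]
Finally, $H_p(B,\ell^p(A)) = 1$ by Lemma \ref{lem:basic}\ref{en:sum}. Hence the $X$-valued Fourier transform $\hat f$ satisfies
\[
\|\hat f\|_{L^q(\widehat B;X)} \leq \|\hat f\|_{L^q(\widehat B;\ell^p(A))} + \|Tf\|_{L^q(\widehat B;W)} \leq 5 \, \|f\|_{\ell^p(B;X)}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walsh}]
The family $\Sec(\T)$ consists of the cyclic groups $\Z_m$, and $\Sec(\D)$ consists of the groups $\Z_2^n$. Any member of one family is $3$-coprime to any member of the other: take $\lambda=2$, so that $\kappa \leq 2$. Define
\[
X = \Bigl( \bigoplus_{n \geq 1} X_{\Z_2^n,3} \Bigr)_{\ell^p}, \qquad Y = \Bigl( \bigoplus_{m \geq 2} X_{\Z_m,3} \Bigr)_{\ell^p}.
\]
By Proposition \ref{prp:block} and Lemma \ref{lem:basic}\ref{en:sum},
\[
H_p(\Z_m,X) \leq 5 \qquad\text{and}\qquad H_p(\Z_2^n,X) \geq \tfrac12 \, 2^{\sqrt{c_p n/3}}
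\]
for all $m$ and $n$. Proposition \ref{prp:reduction} then shows that $H_p(\T,X) < \infty = H_p(\D,X)$. The argument for $Y$ is the same, with the two families exchanged.

Both spaces are closed subspaces of $\ell^p$ sums of finite-dimensional $L^r$ spaces with $p \leq r \leq 2q$. They are therefore separable and uniformly convex.
\end{proof}

\section{Locally compact abelian groups}\label{s:lca}

We first record some elementary facts. Every quotient of a subgroup of a finite abelian group embeds in that group. If $r$ is prime and $l_1 \geq l_2 \geq \cdots$, then $\bigoplus_j \Z_{r^{l_j}}$ embeds in a finite abelian group if and only if $(\Z_{r^{l_j}})^j$ does for every $j$. The \emph{$r$-rank} of a finite abelian group is the number of nontrivial cyclic summands in its $r$-primary part. Subgroups of finite sections of $G$ are again finite sections. Moreover, any finitely many finite sections $C_i/C_i'$ embed in a single one, namely $(\sum_i C_i)/(\bigcap_i C_i')$.

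\begin{lemma}\label{lem:algebra}
Suppose that condition \ref{en:chain} of Theorem \ref{thm:main} fails. Then, for every integer $M \geq 1$, there are $A \in \Sec(G')$ and $\sigma \geq 1$ such that $\log_2 |A| \geq M\sigma/3$, and every $B \in \Sec(G)$ has a subgroup $B_1$ for which both $B_1$ and $B/B_1$ are $\sigma$-coprime to $A$.
\end{lemma}
\begin{proof}
Suppose first that $G$ is annihilated by an integer $\lambda \geq 1$, while $G'$ does not have bounded exponent. Take $\sigma = \log_2(2\lambda)$ and $B_1=B$, and let $A$ be cyclic of sufficiently large prime order, so that $\kappa=1$.

We may now assume that $G'$ has bounded exponent whenever $G$ does. Fix $M$, and consider the following statement.
\begin{itemize}
\item[$(*)$] Whenever $r$ is prime, $k \geq 1$, $n > M$ and $(\Z_{r^k})^n$ is a finite section of $G'$, the group $(\Z_{r^{\lceil k/M \rceil}})^{\lceil n/M \rceil}$ is a finite section of $G$.
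\end{itemize}
We claim that $(*)$ implies condition \ref{en:chain}. By our assumption, the cyclic members of $\Sec(G')$ either all belong to $\Sec(G)$ or have bounded order. So they are admissible as factors of a chain, and it is enough to treat a finite section $A$ of $G'$. Write
\[
A = \bigoplus_r \bigoplus_{i \geq 1} \Z_{r^{k(r,i)}}, \qquad k(r,1) \geq k(r,2) \geq \cdots,
\]
where $r$ ranges over the primes and almost all exponents vanish. Then $A$ is the direct sum of the $M$ cyclic groups $\bigoplus_r \Z_{r^{k(r,i)}}$ and the $M$ groups
\[
E_i = \bigoplus_r \bigoplus_{j \geq 1} \Z_{r^{k(r,i+jM)}},
\]
where $1 \leq i \leq M$. Fix $i$ and put $l(r,j) = \lceil k(r,i+jM)/M \rceil$. Subdividing each cyclic summand, we obtain a chain of length $M$ in $E_i$ whose factors embed in
\[
F = \bigoplus_r \bigoplus_{j \geq 1} \Z_{r^{l(r,j)}}.
\]
The group $A$ contains $(\Z_{r^{k(r,i+jM)}})^{i+jM}$, so $(*)$ shows that $(\Z_{r^{l(r,j)}})^j$ is a finite section of $G$ for all $r$ and $j$. By the facts recorded above, $F$ is a finite section of $G$. Thus $A$ has a chain of length $M+M^2$ with admissible factors, and the claim is proved.

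It follows that $(*)$ is false. Let $A = (\Z_{r^k})^n$ be a finite section of $G'$ that violates it, and set $\sigma = 3\log_2|A|/M$. Since $n>M$, we have $2 \leq r^k \leq |A|^{1/M}$. In particular $\sigma \geq 1$, and to verify $\sigma$-coprimality it is enough to find $\lambda$ and $\kappa$ that are both at most $|A|^{1/M}$.

Put $k' = \lceil k/M \rceil - 1$, so that $0 \leq k' < k/M$. Given $B \in \Sec(G)$, let $B_1$ be the kernel of multiplication by $r^{k'}$. The integer $\lambda = r^{k'}$ annihilates $B_1$, and its kernel on $A$ has order $\kappa = r^{k'n}$. Here $\lambda \leq \kappa \leq |A|^{1/M}$, as required.

The $r$-rank of $B/B_1$ is the number of cyclic summands of order at least $r^{k'+1}$ in the $r$-primary part of $B$. If $B$ is a finite section of $G$, this number is less than $\lceil n/M \rceil$, by the choice of $A$. If $B$ is cyclic, it is at most $1$. In both cases it is at most $n/M$. So the integer $\lambda = r^k \leq |A|^{1/M}$ annihilates $A$, and its kernel on $B/B_1$ has order $\kappa \leq r^{kn/M} = |A|^{1/M}$.
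\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \ref{en:chain}, and let $X$ have Fourier type $p$ with respect to $G$. By Proposition \ref{prp:reduction}, the supremum $C$ in \eqref{eq:uniform} is finite. Lemma \ref{lem:basic}\ref{en:ext} gives $H_p(A,X) \leq \max\{C,M\}^M$ for all $A \in \Sec(G')$. By Proposition \ref{prp:reduction} again, $X$ has Fourier type $p$ with respect to $G'$.

Assume instead that \ref{en:chain} fails. For each $M \geq 1$, take $A_M$ and $\sigma_M$ from Lemma \ref{lem:algebra}, and let $X$ be the $\ell^p$ sum of the spaces $X_{A_M,\sigma_M}$. By \eqref{eq:good} and parts \ref{en:ext} and \ref{en:sum} of Lemma \ref{lem:basic},
\[
H_p(B,X) \leq 25 \qquad \forall B \in \Sec(G).
\]
On the other hand, \eqref{eq:bad} gives $H_p(A_M,X) \geq \frac12 \, 2^{\sqrt{c_p M/3}}$ for all $M$. Proposition \ref{prp:reduction} shows that $X$ has Fourier type $p$ with respect to $G$, but not with respect to $G'$.
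\end{proof}

\begin{remark}
In our examples the exponents $s$ of the summands tend to $q$. Hence these spaces have Fourier type $p_0$ with respect to every group, for all $p_0<p$. We do not know whether the supremum of the exponents $p$ for which a given space has Fourier type $p$ can depend on the infinite group. For operators in place of spaces, it can. Indeed, Theorem \ref{thm:mixed} with $\lambda=2$ shows that the operator from $\ell^p(\widehat\D)$ to $L^{p'}(\D)$ that sums a Walsh series has Fourier type $u$ with respect to $\Z$ for some $u>p$. The diagonal example after that theorem shows that it has no Walsh type larger than $p$.
\end{remark}

\section{Operator spaces}\label{s:cb}

We use the natural operator space structure of $L^r(\R^n)$, obtained by interpolation between the maximal structure on $L^1$ and the minimal structure on $L^\infty$ \cite{Pis03}. For $1 \leq r < \infty$ and an $N \times N$ matrix $F$ with entries in $L^r$,
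\[
\|F\|_{M_N(L^r)} = \sup \bigl\{ \|aFb\|_{L^r(\R^n;S^r)} : a,b \in M_N, \ \|a\|_{S^{2r}} \leq 1, \ \|b\|_{S^{2r}} \leq 1 \bigr\},
\]
where $S^r$ denotes the Schatten class \cite[Lemma 1.7 and Chapter 2]{Pis98}. If $F$ has a single nonzero column $v : \R^n \to \C^N$, then $aFb$ has rank at most one at each point, and the formula becomes
\begin{equation}\label{eq:column}
\|F\|_{M_N(L^r)} = \sup_{\|a\|_{S^{2r}} \leq 1} \bigl\| \, |av| \, \bigr\|_{L^r(\R^n)},
\end{equation}
where $|\cdot|$ is the Euclidean norm.

\begin{proof}[Proof of Theorem \ref{thm:cb}]
The Fourier transform is completely contractive from $L^1$ to $L^\infty$, because $L^1$ is maximal. It is also completely contractive on $L^2$, which is the homogeneous operator Hilbert space. By interpolation, its completely bounded norm from $L^p$ to $L^q$ is at most $1$.

For the lower bound, let $Q=[0,1]^n$, $J = \{1,\dots,m\}^n$ and $N=m^n$. Let $F$ have the single nonzero column
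\[
v(x) = \one_Q(x) \, \bigl( e^{-2\pi i j \cdot x} \bigr)_{j \in J}.
\]
The entries of $v$ are orthonormal and $Q$ has measure one. So, if $\|a\|_{S^{2p}} \leq 1$,
\[
\bigl\| \, |av| \, \bigr\|_p \leq \bigl\| \, |av| \, \bigr\|_2 = \|a\|_{S^2} \leq N^{1/2-1/(2p)} = N^{1/(2q)}.
\]
Hence $\|F\|_{M_N(L^p)} \leq N^{1/(2q)}$.

Identify $\xi \in \R^n$ with the character $x \mapsto e^{2\pi i \xi \cdot x}$, and let $\phi$ be the Fourier transform of $\one_Q$. Then $|\hat v(\xi)|^2 = \sum_{j \in J} |\phi(\xi-j)|^2$. By Parseval's identity, the same sum over all $j \in \Z^n$ equals $1$, and it converges uniformly for $\xi \in Q$. Therefore, for each $\eta \in (0,1)$, there is $R>0$, independent of $m$, such that $|\hat v| \geq 1-\eta$ on $[R,m-R]^n$. Taking $a$ to be $N^{-1/(2q)}$ times the identity in \eqref{eq:column}, we find for $m>2R$ that
\[
\|\hat F\|_{M_N(L^q)} \geq (1-\eta) \, (1-2R/m)^{n/q} \, N^{1/(2q)}.
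\]
Let $m \to \infty$, and then $\eta \to 0$.
\end{proof}

\begin{remark}
The loss of the Babenko--Beckner constant has an entropic counterpart, which suggested the result. Furrer, Berta, Tomamichel, Scholz and Christandl \cite{FBTSC} showed that the improved constant in the entropic uncertainty relation for position and momentum is no longer available in the presence of a quantum memory.
\end{remark}

\end{document}
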